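\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\vp}{\varepsilon}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathscr C}
\newcommand{\I}{\mathcal I}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ovl}{\overline}
\newcommand{\tmin}{\otimes_{\min}}
\newcommand{\tmax}{\otimes_{\max}}

\begin{document}

\title{A note on nuclear pairs of $C^*$-algebras\\ beyond Kirchberg's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct $C^*$-completions $A_S$ of the group algebra of the free group $\F_2$, indexed by the subsets $S\subset\N$, such that $A_S\otimes A_T$ has a unique $C^*$-norm if and only if $S\cap T$ is infinite. Each $A_S$ is an extension of $C^*_\lambda(\F_2)$ by an algebra of compact operators. In particular, uniqueness of the $C^*$-norm on $A\otimes A^{op}$ does not imply the local lifting property (LLP). We deduce an exact description of the relations that can occur as ``$B_x\tmin B_y=B_x\tmax B_y$'' for a family $(B_x)$ of $C^*$-algebras. For separable algebras these are the symmetric $G_\delta$ relations. It also follows that nuclearity, the LLP and the weak expectation property (WEP) are three out of exactly $2^{\cc}$ properties defined by such an equality, where $\cc=2^{\aleph_0}$. Lastly, every WEP algebra of density character $<\cc$ forms a nuclear pair with a separable algebra that is neither LLP nor QWEP. Thus no $C^*$-algebra smaller than $B(\ell_2)$ can test the LLP.
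\end{abstract}

A pair $(A,B)$ of $C^*$-algebras is called \emph{nuclear} if $A\tmin B=A\tmax B$. When neither algebra is nuclear, the one general sufficient condition is Kirchberg's: one has the WEP and the other has the LLP. This theorem underlies the tensor product form of the Connes embedding problem. It is also what turns a completely bounded lifting into a strong similarity in Pisier's note \cite{P26}.

We show here that it has no converse, and that no countable list of theorems of the same kind can account for all nuclear pairs. In \S\ref{s1} and \S\ref{s2} we produce separable algebras $A_S$ $(S\subset \N)$ such that
$$(A_S,A_T)\ \text{is nuclear}\iff S\cap T\ \text{is infinite}$$
(Theorem \ref{main}). In \S\ref{s3} we use them to determine all the patterns that nuclear pairs can form, both for separable algebras and in general (Theorem \ref{patterns}). In \S\ref{s4} we prove that such pairs are abundant: there is a fixed family of $\cc$ separable algebras, none of them LLP or QWEP, such that any separable WEP algebra forms a nuclear pair with all but countably many of them (Theorem \ref{test}). The same theorem shows that the least density character of a test algebra for the LLP is exactly $\cc$.

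\begin{rem}
The first non-nuclear $A$ with $(A,A^{op})$ nuclear is due to Kirchberg \cite[Th.~1.2]{K1}. It is an extension of a cone by the compact operators, and it is noted in \cite[\S1]{P20} that it is unclear whether such an example can have the LLP. The example of \cite{P20} has both the WEP and the LLP. In the other direction, $(B(\ell_2),B(\ell_2))$ is not nuclear by \cite{JP}, and $(C^*(\F_\infty),C^*(\F_\infty))$ is not nuclear by \cite{MIP} and \cite{K1}. In contrast with the LLP, nuclearity has a separable test algebra (see \cite{Ka,Har}). So does the WEP, for which any separable unital non-nuclear algebra with the lifting property will do \cite[Th.~C]{R}.
\end{rem}

\begin{rem}
Several ideas below are borrowed. Making the max-norm of a quotient visible on finite dimensional pieces is Kirchberg's strategy in \cite{K1}. Sequences of unitary matrices that are mutually far apart come from \cite{JP}, and their subsequences are used in \cite{OP} to produce many $C^*$-norms. The counting in \S\ref{s4} is in the spirit of the separability argument of \cite{JP}. The deformation along a quasicentral approximate unit in \S\ref{s2} is inspired by \cite{V}.
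\end{rem}

\begin{rem}
In every nuclear pair constructed here, at least one algebra has the WEP. We were unable to decide whether this is necessary, or whether two exact non-nuclear algebras can form a nuclear pair.
\end{rem}

We write $\otimes$ for the algebraic tensor product and u.c.p.\ for unital completely positive. An algebra is QWEP if it is a quotient of a WEP algebra. Besides basic facts on tensor products and exactness (see \cite{BO,Pb}), we use the following results.
\begin{itemize}
\item[(F1)] \cite{K1,K2} $A$ has the WEP iff $(A,C^*(\F_\infty))$ is nuclear, and $A$ has the LLP iff $(A,B(\ell_2))$ is nuclear. If $A$ has the WEP and $B$ the LLP, then $(A,B)$ is nuclear. If $(A,A^{op})$ is nuclear, then $A$ has the WEP.
\item[(F2)] For $2\le n\le\infty$, every u.c.p.\ map from $C^*(\F_n)$ to a quotient of a unital $C^*$-algebra has a u.c.p.\ lifting, so $C^*(\F_n)$ has the LLP \cite{K2}. Its finite dimensional representations separate points \cite{C}. The algebra $C^*_\lambda(\F_2)$ is QWEP (see \cite[\S13.3]{BO}).
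\item[(F3)] \cite[\S3]{K1} Every separable subset of a $C^*$-algebra $A$ lies in a separable $C^*$-subalgebra $A_0$ that is \emph{max-injective}, i.e.\ $A_0\tmax D\to A\tmax D$ is isometric for all $D$.
\item[(F4)] \cite{HT} Let $(X_1,X_2)$ be a free semicircular pair for a faithful trace $\tau$. There are Hermitian matrices $X_1^{(N)},X_2^{(N)}\in M_N$ such that ${\rm tr}_N P(X^{(N)})\to\tau (P(X))$ and $\|P(X^{(N)})\|\to\|P(X)\|$ for every non-commutative polynomial $P$.
\end{itemize}
The negative solution \cite{MIP} of the Connes embedding problem is used only to see that the algebras of \S\ref{s4} are not QWEP.

\section{Examples of nuclear pairs (among the completions of $\CC[\F_2]$)}\label{s1}

Let $\F=\F_2$, with free generators $g_1,g_2$. Let $\C=C^*(\F)$, with canonical unitaries $U_g$, and $\C_\lambda=C^*_\lambda(\F)$. Let $\I$ be the kernel of $\lambda:\C\to\C_\lambda$. We identify unitary representations of $\F$ with unital $*$-homomorphisms on $\C$. For $t\in\C\otimes\C$ we set
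$$\|t\|_{\lambda,\max}=\|(\lambda\otimes\lambda)(t)\|_{\C_\lambda\tmax\C_\lambda}.$$

Let $(s_1,\dots,s_4)=(g_1,g_1^{-1},g_2,g_2^{-1})$ and $\mu=\frac14\sum_{i}U_{s_i}\otimes U_{s_i}$. For every representation $\pi$,
\begin{equation}\label{kesten}
\|(\pi\otimes\lambda)(\mu)\|_{\min}=\sqrt3/2,\qquad\text{whereas}\qquad\|\mu\|_{\lambda,\max}=1.
\end{equation}
The first equality is Fell's absorption principle together with Kesten's formula. The second holds because the product of the left and right regular representations fixes $\delta_e$.

For a finitely supported $f:\F\to M_d$ put $\pi(f)=\sum_g f(g)\otimes\pi(g)$. We call $\pi$ \emph{$d$-tempered} if
$$\|\pi(f)\|\le(1+1/d)\|\lambda(f)\|$$
for all $f:\F\to M_d$ supported on the words of length $\le d$. This condition gets stronger as $d$ grows. It is stable under direct sums and complex conjugation.

\begin{lem}\label{temp}
For a sequence of representations $(\pi_n)$, we have $\|\pi_n(x)\|\to0$ for all $x\in\I$ iff for each $d$ the representation $\pi_n$ is $d$-tempered for all large $n$.
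\end{lem}
\begin{proof}
The first condition says that $(\pi_n)$, viewed modulo null sequences, factors through $\C_\lambda$. Equivalently, $\limsup_n\|\pi_n(f)\|\le\|\lambda(f)\|$ for all finitely supported matrix valued $f$. The second condition clearly implies this. Conversely, fix $d$. The $M_d$-valued $f$ supported on words of length $\le d$ with $\|\lambda(f)\|=1$ form a compact set, on which the functions $f\mapsto\|\pi_n(f)\|$ are equicontinuous. So the bound on the $\limsup$ holds uniformly on that set.
\end{proof}

Theorem \ref{approx} below says that for any $t\in\CC[\F]\otimes\CC[\F]$, any $d$ and any $\vp>0$, there is a \emph{finite dimensional} $d$-tempered $\rho$ with $\|(\rho\otimes\rho)(t)\|>\|t\|_{\lambda,\max}-\vp$. Granting this, enumerate as $(t_j)$ the elements of $\CC[\F]\otimes\CC[\F]$ with coefficients in $\mathbb Q+i\mathbb Q$. Taking direct sums, we choose by induction integers $30\le d_1<d_2<\cdots$ and finite dimensional representations $\rho_k$ such that
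\begin{itemize}
\item $d_k\ge\dim\rho_l$ for all $l<k$,
\item $\rho_k$ is $d_k$-tempered and unitarily equivalent to $\ovl{\rho_k}$,
\item $\|(\rho_k\otimes\rho_k)(t_j)\|>\|t_j\|_{\lambda,\max}-1/k$ for all $j\le k$.
\end{itemize}
By density we have
\begin{equation}\label{diag}
\forall t\in\C\otimes\C\qquad\|t\|_{\lambda,\max}\le\liminf_k\|(\rho_k\otimes\rho_k)(t)\|.
\end{equation}
Put $\rho_\infty=\lambda$. Since $(31/30)\sqrt3/2<0.9$, the first two conditions and \eqref{kesten} give
\begin{equation}\label{off}
\|(\rho_k\otimes\rho_l)(\mu)\|_{\min}\le0.9\qquad\text{unless }k=l<\infty.
\end{equation}

For $S\subset\N$ we now define
$$\rho_S=\lambda\oplus\bigoplus_{k\in S}\rho_k\qquad\text{and}\qquad A_S=\rho_S(\C).$$
By Lemma \ref{temp} the ideal $J_S=\rho_S(\I)$ consists of compact operators, so it is nuclear. Moreover $A_S/J_S=\C_\lambda$, so $A_S$ is not nuclear. The next lemma is standard.

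\begin{lem}\label{ideal}
Let $J$ be a nuclear ideal of $A$, with quotient map $q$. For any $C^*$-algebra $B$ and any $t\in A\otimes B$,
$$\|t\|_{\max}=\max\{\|t\|_{\min},\ \|(q\otimes Id)(t)\|_{(A/J)\tmax B}\}.$$
\end{lem}
\begin{proof}
Only ``$\le$'' needs a proof. Let $\pi,\sigma$ be commuting representations of $A,B$ on $H$, and let $H_0$ be the closed span of $\pi(J)H$. This subspace reduces $\pi$ and $\sigma$. On $H_0^\perp$ the representation $\pi$ factors through $A/J$. On $H_0$ the operator $(\pi.\sigma)(t)$ is the strong limit of $(\pi.\sigma)((e_\alpha\otimes1)t)$, where $(e_\alpha)$ is an approximate unit of $J$. Since $(e_\alpha\otimes1)t\in J\otimes B$ and $J$ is nuclear, these operators have norm at most $\|t\|_{\min}$.
\end{proof}

\begin{thm}\label{main}
The pair $(A_S,A_T)$ is nuclear if and only if $S\cap T$ is infinite.
\end{thm}
\begin{proof}
Applying Lemma \ref{ideal} in each variable, we find for $t\in\C\otimes\C$
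$$\|(\rho_S\otimes\rho_T)(t)\|_{\max}=\max\{\|(\rho_S\otimes\rho_T)(t)\|_{\min},\ \|t\|_{\lambda,\max}\}.$$
Hence the pair is nuclear iff
\begin{equation}\label{crit}
\forall t\in\C\otimes\C\qquad \|t\|_{\lambda,\max}\le\sup\{\|(\rho_k\otimes\rho_l)(t)\|_{\min}\mid k\in S\cup\{\infty\},\ l\in T\cup\{\infty\}\}.
\end{equation}
If $S\cap T$ is infinite, this follows from \eqref{diag}.

Now assume $S\cap T$ finite. No non-zero finite dimensional representation $\pi$ vanishes on $\I$. Indeed, \eqref{kesten} would give $\|(\ovl\pi\otimes\pi)(\mu)\|\le\sqrt3/2$, although $\ovl\pi\otimes\pi$ has an invariant vector. Thus the finite dimensional representation $\rho=\oplus_{k\in S\cap T}\rho_k$ satisfies $\rho(\I)=\rho(\C)$. So there is $x\in\I$ with $0\le x\le1$ and $\rho_k(x)=1$ for all $k\in S\cap T$. For $t=((1-x)\otimes1)\mu$, the left side of \eqref{crit} equals $1$ by \eqref{kesten}, while the right side is at most $0.9$ by \eqref{off}.
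\end{proof}

\begin{cor}\label{op}
If $S$ is infinite, then $(A_S,A_S^{op})$ is nuclear and $A_S$ has the WEP. If $\N\setminus S$ is infinite, then $A_S$ fails the LLP. Thus there is a separable unital $A$ without the LLP such that $A\otimes A^{op}$ has a unique $C^*$-norm.
\end{cor}
\begin{proof}
Since $\rho_S$ is equivalent to its conjugate, $U_g\mapsto U_{g^{-1}}$ induces an isomorphism $A_S\simeq A_S^{op}$. The first assertion then follows from Theorem \ref{main} and (F1). If $T=\N\setminus S$ is infinite, then $A_T$ has the WEP and $(A_S,A_T)$ is not nuclear. By (F1), $A_S$ fails the LLP.
\end{proof}

\begin{rem}\label{redundant}
Applying \eqref{diag} to $t=x\otimes1$ shows that the summand $\lambda$ is redundant when $S$ is infinite: the representation $\oplus_{k\in S}\rho_k$ of $A_S$ is already faithful.
\end{rem}

\section{The max-norm and almost tempered representations}\label{s2}

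We first recall the known inequality
\begin{equation}\label{qwep}
\forall t\in\C\otimes\C\qquad\|t\|_{\lambda,\max}\le\|t\|_{\min}.
\end{equation}
To check it, use (F2) to write $\C_\lambda$ as a quotient of a unital WEP algebra $W$ and to lift $\lambda$ to a u.c.p.\ map $v:\C\to W$. Since $(W,\C)$ is nuclear, we have
$$\|t\|_{\lambda,\max}\le\|(v\otimes Id)(t)\|_{W\tmax\C}=\|(v\otimes Id)(t)\|_{W\tmin\C}\le\|t\|_{\min}.$$

By \eqref{qwep} and (F2), finite dimensional representations nearly reach the value $\|t\|_{\lambda,\max}$. The problem is to make them almost tempered. Tensoring with $\lambda$ would make them tempered, but it would destroy the lower bound. We will therefore tensor with $\lambda$ only ``inside the ideal $\I$''.

\begin{thm}\label{approx}
Let $t\in\CC[\F]\otimes\CC[\F]$, $d\ge1$ and $\vp>0$. There is a finite dimensional $d$-tempered representation $\rho$ such that $\|(\rho\otimes\rho)(t)\|>\|t\|_{\lambda,\max}-\vp$.
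\end{thm}
\begin{proof}
Let $D=C^*(1,X_1,X_2)$ with $X_j$ as in (F4). It is exact, being a subalgebra of the nuclear Toeplitz--Cuntz algebra. Let $\phi:\mathbb R\to[0,2\pi]$ be $2\pi$ times the distribution function of the semicircle law, and put $H_j=\phi(X_j)$. For $0\le r\le1$ define a representation $w_r$ of $\F$ in $D$ by $w_r(g_j)=\exp(irH_j)$. The $w_1(g_j)$ are free Haar unitaries, so $w_1$ extends to an embedding of $\C_\lambda$ in $D$.

Let $(e_n)$ be an approximate unit of $\I$ that is quasicentral in $\C$. We define $\sigma_n:\C\to\C\tmin D$ by
$$\sigma_n(U_{g_j})=(U_{g_j}\otimes1)\exp(i\,e_n\otimes H_j)\qquad(j=1,2).$$
We claim that
\begin{equation}\label{claim}
\forall x\in\I\qquad\|\sigma_n(x)\|\to0.
\end{equation}

To see this, work in $\ell_\infty(\C\tmin D)/c_0(\C\tmin D)$. Let $h$ be the class of $(e_n\otimes1)$, and let $L$ be the $C^*$-algebra generated by $h$ and the constant sequences. Then $h$ is central in $L$, $0\le h\le1$, and $1-h$ annihilates $\I\tmin D$. The class $\sigma$ of $(\sigma_n)$ is a $*$-homomorphism from $\C$ to $L$, and we must show $\sigma(\I)=0$.

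Let $\theta$ be an irreducible representation of $L$. Then $\theta(h)$ is a scalar $r\in[0,1]$, and $\theta\sigma=\theta\sigma^r$, where $\sigma^r:\C\to\C\tmin D$ is given by $\sigma^r(U_g)=U_g\otimes w_r(g)$. Let $x\in\I$.
\begin{itemize}
\item If $r=1$, then $\sigma^1(x)=0$ by Fell's principle applied to the second factor.
\item If $r<1$, then $\theta$ vanishes on $\I\tmin D$. By Fell's principle applied to the first factor, $(\lambda\otimes Id)\sigma^r(x)=0$. Since $D$ is exact, this means $\sigma^r(x)\in\I\tmin D$.
\end{itemize}
In both cases $\theta\sigma(x)=0$, which proves \eqref{claim}.

By Lemma \ref{temp} we may fix $n$ such that $\sigma_n$ is $(d+1)$-tempered. Consider the u.c.p.\ map $u=(Id\otimes\tau)\sigma_n:\C\to\C$. Since $\lambda(e_n)=0$ we have $(\lambda\otimes Id)\sigma_n(x)=\lambda(x)\otimes1$ for all $x\in\C$, and hence $\lambda u=\lambda$. Thus \eqref{qwep} gives
$$\|t\|_{\lambda,\max}=\|(u\otimes u)(t)\|_{\lambda,\max}\le\|(u\otimes u)(t)\|_{\min}.$$
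By (F2) there is a representation $\pi:\C\to M_m$ such that
\begin{equation}\label{lower}
\|(\pi u\otimes\pi u)(t)\|>\|t\|_{\lambda,\max}-\vp.
\end{equation}

It remains to replace $D$ by matrices. Let $\rho'=(\pi\otimes Id)\sigma_n:\C\to M_m\otimes D$, which is $(d+1)$-tempered. Define $\rho^{(N)}:\C\to M_m\otimes M_N$ by
$$\rho^{(N)}(U_{g_j})=(\pi(U_{g_j})\otimes1)\exp\big(i\,\pi(e_n)\otimes\phi(X_j^{(N)})\big).$$
By (F4), $X_j\mapsto(X_j^{(N)})_N$ defines a $*$-homomorphism from $D$ to $\prod M_N/\oplus M_N$, under which $\tau$ becomes the limit of the normalized traces. After tensoring with $M_m$, it takes $\rho'(x)$ to the class of $(\rho^{(N)}(x))_N$. This has two consequences.

First, $\limsup_N\|\rho^{(N)}(f)\|\le\|\rho'(f)\|$ for every finitely supported matrix valued $f$. By the compactness argument of Lemma \ref{temp}, $\rho^{(N)}$ is $d$-tempered for large $N$.

Second, the maps $u_N=(Id\otimes{\rm tr}_N)\rho^{(N)}$ converge pointwise to $(Id\otimes\tau)\rho'=\pi u$. By \eqref{lower}, for large $N$,
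$$\|(\rho^{(N)}\otimes\rho^{(N)})(t)\|\ge\|(u_N\otimes u_N)(t)\|>\|t\|_{\lambda,\max}-\vp.$$
We take $\rho=\rho^{(N)}$ for such an $N$.
\end{proof}

\section{The possible patterns of nuclear pairs}\label{s3}

Let $X$ be a set and $R\subset X\times X$ a symmetric relation, with no assumption on the diagonal. We say that a family of $C^*$-algebras $(B_x)_{x\in X}$ \emph{realizes} $R$ if
$$\forall x,y\in X\qquad(B_x,B_y)\ \text{is nuclear}\iff(x,y)\in R.$$
A \emph{rectangle} is a set $Y\times Z$ with $Y,Z\subset X$. We call $R$ a \emph{$G_\delta$ relation} if it is a countable intersection of countable unions of rectangles. We will use that a pair of $c_0$-direct sums is nuclear iff each summand of the first forms a nuclear pair with each summand of the second.

Let $K=\{0,1\}^{\N}$. For a finite binary word $\sigma$, let $[\sigma]\subset K$ be the corresponding cylinder.

\begin{lem}\label{code}
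Let $G$ be a symmetric $G_\delta$ subset of $K\times K$ containing the diagonal. There are sets $S(p)$ of even integers $(p\in K)$ such that $S(p)\cap S(q)$ is infinite iff $(p,q)\in G$.
\end{lem}
\begin{proof}
Write $G=\cap_n O_n$ with $O_n$ open, symmetric and decreasing. Consider the rectangles $[\sigma]\times[\sigma']\subset O_n$ with $|\sigma|=|\sigma'|\ge n$. Any two are nested or disjoint, so the maximal ones partition $O_n$. We label by distinct even integers the triples $(n,\sigma,\sigma')$ arising from these maximal rectangles, and we set
$$S(p)=\{(n,\sigma,\sigma')\mid p\in[\sigma]\cup[\sigma']\}.$$
If $(p,q)\in G$, then $S(p)\cap S(q)$ contains a triple for each $n$.

If $(p,q)\notin G$, then $p\ne q$, and $(p,q)\notin O_n$ for all $n$ beyond some $n_0$. At most $2n_0$ triples have $(p,q)$ or $(q,p)$ in $[\sigma]\times[\sigma']$. For any other triple in $S(p)\cap S(q)$, the points $p,q$ lie together in $[\sigma]$ or in $[\sigma']$. Then $n\le|\sigma|=|\sigma'|$ is bounded by the length of their common prefix. So $S(p)\cap S(q)$ is finite.
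\end{proof}

\begin{thm}\label{patterns}
Let $R$ be a symmetric relation on a set $X$.
\begin{itemize}
\item[{\rm(i)}] $R$ is realized by separable $C^*$-algebras iff it is a $G_\delta$ relation.
\item[{\rm(ii)}] $R$ is realized by $C^*$-algebras iff its complement is a union of at most $\cc$ rectangles.
\end{itemize}
In both cases the algebras can all be chosen with the WEP and without the LLP.
\end{thm}
\begin{proof}
(i) Let $R$ be a $G_\delta$ relation. The indicator functions of the sides of the countably many rectangles involved define a map $X\to K$. Under this map $R$ is the inverse image of a $G_\delta$ subset of $K\times K$, which we may intersect with its flip. So we may assume that $X=K$ and that $R$ is a $G_\delta$ subset of $K\times K$.

On $K\times\{0,1\}$, which is homeomorphic to $K$, let $G$ be the union of the diagonal and of the set of all $((x,a),(y,b))$ with $(x,y)\in R$. Lemma \ref{code} applies to $G$. We put
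$$B_x=A_{S(x,0)}\oplus A_{S(x,1)}.$$
If $(x,y)\in R$, the four pairs of summands are nuclear by Theorem \ref{main}. If not, then $(A_{S(x,0)},A_{S(y,1)})$ is not nuclear, even when $x=y$. So $(B_x)$ realizes $R$. Each $S(x,a)$ is infinite with infinite complement, so $B_x$ has the WEP and fails the LLP by Corollary \ref{op}.

Conversely, let separable algebras $B_x$ realize $R$, and choose a dense sequence $b^x=(b^x_i)$ in each $B_x$. Give $X$ the coarsest topology that makes $x\mapsto\|P(b^x)\|$ continuous for every $*$-polynomial $P$ over $\mathbb Q+i\mathbb Q$ without constant term. This topology has a countable base, so every open subset of $X\times X$ is a countable union of rectangles. For a finite rational matrix $c$ put $t_c(x,y)=\sum c_{ij}b_i^x\otimes b_j^y$.

Suppose $(x_n,y_n)\to(x,y)$, and let $\mathcal U$ be a free ultrafilter. Ultraproducts of commuting representations of $B_{x_n}$ and $B_{y_n}$ yield commuting representations of $B_x$ and $B_y$. Hence
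$$\lim\nolimits_{\mathcal U}\|t_c(x_n,y_n)\|_{\max}\le\|t_c(x,y)\|_{\max}.$$
Faithful representations of $B_{x_n}$ on $H_n$ and of $B_{y_n}$ on $H'_n$ yield faithful representations of $B_x$ and $B_y$ on the ultraproducts $H$ and $H'$. Their Hilbert space tensor product embeds in the ultraproduct of the spaces $H_n\otimes_2H'_n$, whence
$$\|t_c(x,y)\|_{\min}\le\lim\nolimits_{\mathcal U}\|t_c(x_n,y_n)\|_{\min}.$$
So $\|t_c\|_{\max}-\|t_c\|_{\min}$ is upper semicontinuous on $X\times X$. Therefore
$$R=\bigcap_{c,n}\{\|t_c\|_{\max}-\|t_c\|_{\min}<1/n\}$$
is a $G_\delta$ relation.

(ii) Apply (i) to the open relation on $K\times\{0,1\}$ that omits only the pairs $((p,0),(p,1))$ and their flips. We get separable WEP algebras $E_p,E'_p$ $(p\in K)$ without the LLP, such that all pairs formed from them are nuclear except $(E_p,E'_p)$ and $(E'_p,E_p)$.

Suppose the complement of $R$ is $\cup_{p\in K}Y_p\times Z_p$. We may assume that one of these rectangles is $X\times\emptyset$. Let $B_x$ be the $c_0$-direct sum of the $E_p$ with $x\in Y_p$ and of the $E'_p$ with $x\in Z_p$. This sum is non-empty, so $B_x$ has the WEP and fails the LLP. The pair $(B_x,B_y)$ fails to be nuclear iff $(x,y)$ or $(y,x)$ lies in some $Y_p\times Z_p$. By symmetry this means $(x,y)\notin R$.

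Conversely, let $(B_x)$ realize $R$. For a separable $A$, let $X_A$ be the set of $x$ such that $B_x$ has a max-injective subalgebra isomorphic to $A$. Passing to max-injective subalgebras changes neither the min-norm nor the max-norm. So by (F3) the complement of $R$ is the union of the rectangles $X_A\times X_B$ over the non-nuclear separable pairs $(A,B)$. Up to isomorphism there are at most $\cc$ such pairs.
\end{proof}

\begin{cor}
\begin{itemize}
\item[{\rm(i)}] Every symmetric relation on a set of cardinality $\le\cc$ is realized. On a countable set it is realized by separable algebras.
\item[{\rm(ii)}] Fewer than $\cc$ true statements of the form ``if $A$ has property $\mathcal P$ and $B$ has property $\mathcal Q$, then $(A,B)$ is nuclear'' cannot cover all separable nuclear pairs.
\item[{\rm(iii)}] As $B$ runs over all $C^*$-algebras, there are exactly $2^{\cc}$ distinct classes $\{A\mid(A,B)\text{ is nuclear}\}$.
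\end{itemize}
\end{cor}
\begin{proof}
(i) Points are rectangles.

(ii) Realize the equality relation on $K$ by separable algebras $B_x$. Each statement covers a rectangle contained in the diagonal, hence at most one of the pairs $(B_x,B_x)$.

(iii) For $Y\subset K$ let $B_Y=\oplus_{p\in Y}E_p$, with $E_p$ as in the preceding proof. Then $(E'_p,B_Y)$ is nuclear iff $p\notin Y$, which gives $2^{\cc}$ classes. By (F3), the class attached to $B$ depends only on the set of isomorphism types of its separable max-injective subalgebras. So there are no more than $2^{\cc}$.
\end{proof}

\section{Test algebras for the LLP}\label{s4}

So far we have constructed both members of the pair. We now let one of them be an arbitrary WEP algebra.

Fix $\gamma=0.99$. A $4$-tuple $a=(a_1,\dots,a_4)$ in a unital $C^*$-algebra will be called \emph{$S$-admissible} if
$$\|a_i\|\le1\quad(1\le i\le4)\qquad\text{and}\qquad\Big\|\frac14\sum_i a_i\otimes\rho_k(s_i)\Big\|\le\gamma\quad(k\in S).$$
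Identify $\N$ with the set of finite binary words. For $\beta\in K$ let $S_\beta\subset\N$ be the set of prefixes of $\beta$. Let $P_\beta$ be the universal unital $C^*$-algebra generated by an $S_\beta$-admissible tuple $a^\beta$.

\begin{thm}\label{test}
No $P_\beta$ has the LLP, and no $P_\beta$ is QWEP. However, if $B$ has the WEP and has a dense subset of cardinality at most $\kappa$, with $\kappa$ infinite, then $(P_\beta,B)$ is nuclear for all $\beta\in K$ outside a set of cardinality at most $\kappa$.
\end{thm}

The main point is that a tuple of matrices cannot be strongly correlated with many disjoint groups of $\rho_k$'s at once. It can thus be made admissible for one of them by cutting off a small corner.

\begin{lem}\label{cut}
For every $\eta>0$ there is an integer $N$ with the following property. Let $m\ge1$, let $a_1,\dots,a_4\in M_m$ be contractions, and let $\omega$ be a positive functional on $M_m$ with $\omega(1)\le1$. Let $T_1,\dots,T_N\subset\N$ be pairwise disjoint. Then there are $n\le N$ and a projection $p\in M_m$ such that $\omega(1-p)\le\eta$ and $(pa_ip)$ is $T_n$-admissible.
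\end{lem}
\begin{proof}
Since $\omega$ is dominated by twice a faithful state, we may assume that it is a faithful state. In a suitable basis, $\omega(x)=\sum_j\delta_jx_{jj}$ with $\delta_j>0$. Let $\Omega=\sum_j\delta_j^{1/2}e_j\otimes e_j$, and let $\ovl y$ denote the entrywise conjugate of a matrix $y$. Then
$$[x,y]=\langle(x\otimes\ovl y)\Omega,\Omega\rangle=\sum_{j,k}(\delta_j\delta_k)^{1/2}x_{jk}\ovl{y_{jk}}$$
is an inner product on $M_m$, with $[x,x]=[\ovl x,\ovl x]\le\|x\|^2$.

Let $V_n=A_{T_n}$ and $v^n_i=\rho_{T_n}(s_i)$, and put $Y_n=\frac14\sum_ia_i\otimes v_i^n$. Fix an integer $\ell\ge1$. Then
$$z_n:=(Y_n^*Y_n)^\ell=\E_w\,a_w\otimes v^n_w,$$
where $\E_w$ is the average over $w=(i_1,\dots,i_{2\ell})\in\{1,\dots,4\}^{2\ell}$, where $a_w=a_{i_1}^*a_{i_2}\cdots a_{i_{2\ell-1}}^*a_{i_{2\ell}}$, and similarly for $v_w^n$.

On the self-adjoint part of $M_m\otimes V_n$ consider the sublinear functional
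$$Q_n(z)=\inf\{\omega(e)\mid e=e^*\in M_m,\ z\le e\otimes1\}.$$
By Hahn--Banach there is a linear form $\psi_n\le Q_n$ with $\psi_n(z_n)=Q_n(z_n)$. We have $Q_n(z)\le0$ for $z\le0$, and $Q_n(x\otimes1)=\omega(x)$. Hence $\psi_n$ extends to a state with $\psi_n(x\otimes1)=\omega(x)$. By the usual correspondence between positive functionals on $M_m\otimes V_n$ and completely positive maps into $M_m$, the formula
$$u_n(y)_{jk}=(\delta_j\delta_k)^{-1/2}\psi_n(e_{jk}\otimes y)$$
defines a u.c.p.\ map $u_n:V_n\to M_m$. It satisfies $\psi_n(x\otimes y)=[x,\ovl{u_n(y)}]$.

Put $y_w=\sum_nu_n(v_w^n)$. By Cauchy--Schwarz,
$$\sum_nQ_n(z_n)=\E_w[a_w,\ovl{y_w}]\le\big(\E_w[y_w,y_w]\big)^{1/2}.$$
To estimate the right side, let $M_{nn'}=\frac14\sum_iv_i^n\otimes\ovl{v_i^{n'}}\in V_n\tmin\ovl{V_{n'}}$. Then
$$\E_w[u_n(v^n_w),u_{n'}(v^{n'}_w)]=\big\langle(u_n\otimes\ovl{u_{n'}})\big((M_{nn'}^*M_{nn'})^\ell\big)\Omega,\Omega\big\rangle.$$
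We always have $\|M_{nn'}\|\le1$. For $n\ne n'$ we have $\|M_{nn'}\|\le0.9$ by \eqref{off}, because $T_n\cap T_{n'}=\emptyset$ and each $\rho_k$ is equivalent to its conjugate. Therefore $\E_w[y_w,y_w]\le N+N^2(0.9)^{2\ell}$, and for some $n$
$$Q_n(z_n)\le N^{-1/2}+(0.9)^\ell.$$

For this $n$ choose $e$ with $z_n\le e\otimes1$ and $\omega(e)\le2N^{-1/2}+2(0.9)^\ell$. Note that $e\ge0$. Let $p$ be the spectral projection of $e$ for $[0,\gamma^{2\ell}]$. For a unit vector $\zeta$ in the range of $p\otimes1$, Jensen's inequality gives
$$\|Y_n\zeta\|^{2\ell}\le\langle z_n\zeta,\zeta\rangle\le\langle(e\otimes1)\zeta,\zeta\rangle\le\gamma^{2\ell}.$$
So $\|Y_n(p\otimes1)\|\le\gamma$, and $(pa_ip)$ is $T_n$-admissible. Finally,
$$\omega(1-p)\le\gamma^{-2\ell}\omega(e)\le2\gamma^{-2\ell}N^{-1/2}+2(0.9/\gamma^2)^\ell.$$
Since $\gamma^2>0.9$, this is at most $\eta$ if we choose first $\ell$ and then $N$ large enough, depending only on $\eta$.
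\end{proof}

Now let $B$ have the WEP. Let $W$ be a finite set of words in four letters and their adjoints, containing all suffixes of its elements, including the empty word. Let $b_w\in B$ for $w\in W$. For a tuple $a$, let $a_w$ be the word $w$ evaluated at $a$, and put $t(a)=\sum_{w\in W}a_w\otimes b_w$. We define
$$f_{\min}(\beta)=\|t(a^\beta)\|_{P_\beta\tmin B}\qquad\text{and}\qquad f_{\max}(\beta)=\|t(a^\beta)\|_{P_\beta\tmax B}.$$

\begin{lem}\label{semi}
For every $\beta\in K$ we have $\displaystyle f_{\max}(\beta)\le\liminf_{\beta'\to\beta,\ \beta'\ne\beta}f_{\min}(\beta')$.
\end{lem}
\begin{proof}
If not, there are $\vp>0$ and $\beta_n\to\beta$ with $\beta_n\ne\beta$ such that
\begin{equation}\label{contra}
\forall n\qquad f_{\min}(\beta_n)\le f_{\max}(\beta)-2\vp.
\end{equation}
Passing to a subsequence, we may assume that the $\beta_n$ branch off from $\beta$ at distinct levels. Then the sets $T_n=S_{\beta_n}\setminus S_\beta$ are pairwise disjoint. Let $\Lambda=\sum_w|w|\,\|b_w\|$. Choose $\eta>0$ with $2\Lambda(|W|\eta)^{1/2}<\vp$, and let $N$ be given by Lemma \ref{cut}. The set $S_0=\cup_{n\le N}(S_{\beta_n}\cap S_\beta)$ is finite.

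We first find an $S_0$-admissible tuple $a$ in some $M_m$ such that
\begin{equation}\label{model}
\|t(a)\|_{M_m(B)}>f_{\max}(\beta)-\vp.
\end{equation}
Choose $0<r<1$ with $\|t(ra^\beta)\|_{\max}>f_{\max}(\beta)-\vp$. Write $P_\beta=C/J$ with $C=C^*(\F_\infty)$, and lift the $a_i^\beta$ to contractions $c_i\in C$. As $e$ runs through an approximate unit of $J$, the norm of $\frac14\sum_ic_i(1-e)\otimes\rho_k(s_i)$ tends to the quotient norm, which is at most $\gamma$ for $k\in S_0$. Since $S_0$ is finite, for a suitable $e$ the tuple $c'=(rc_i(1-e))$ is an $S_0$-admissible lifting of $ra^\beta$. Since $B$ has the WEP,
$$\|t(c')\|_{C\tmin B}=\|t(c')\|_{C\tmax B}\ge\|t(ra^\beta)\|_{\max}.$$
By (F2), the image $a$ of $c'$ under a suitable finite dimensional representation of $C$ satisfies \eqref{model}.

Assume $B\subset B(H)$, and pick a unit vector $\xi\in\CC^m\otimes H$ with $\|t(a)\xi\|>f_{\max}(\beta)-\vp$. We apply Lemma \ref{cut} to
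$$\omega(x)=|W|^{-1}\sum_{w\in W}\langle(a_w^*xa_w\otimes1)\xi,\xi\rangle.$$
We obtain $n\le N$ and a projection $p$ such that $a'=(pa_ip)$ is $T_n$-admissible and
$$\forall w\in W\qquad\|((1-p)a_w\otimes1)\xi\|\le(|W|\eta)^{1/2}.$$
Being a compression of $a$, the tuple $a'$ is also $S_0$-admissible. Hence it is $S_{\beta_n}$-admissible.

If $w=xv$ with $x$ a single letter, then
$$a'_w-a_w=a'_x(a'_v-a_v)-pa_x(1-p)a_v-(1-p)a_w.$$
By induction on the length, $\|((a'_w-a_w)\otimes1)\xi\|\le2|w|(|W|\eta)^{1/2}$ for all $w\in W$. Therefore $\|t(a')\xi-t(a)\xi\|<\vp$, and
$$f_{\min}(\beta_n)\ge\|t(a')\|>f_{\max}(\beta)-2\vp.$$
This contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{test}]
Let $S=S_\beta$ and consider $\frac14\sum_ia_i^\beta\otimes\rho_S(s_i)\in P_\beta\otimes A_S$. Its min-norm is at most $\gamma$ by Remark \ref{redundant}. By \eqref{kesten} the tuple $(\lambda(s_i))$ is $S$-admissible, so this tensor maps to $(\lambda\otimes\lambda)(\mu)$ and its max-norm is $1$. Since $A_S$ has the WEP, $P_\beta$ fails the LLP. Next, the free generators of $C^*(\F_4)$ multiplied by $\gamma$ form an admissible tuple. So $C^*(\F_4)$ is a quotient of $P_\beta$. It is not QWEP by \cite{MIP} and \cite{K1}, and hence neither is $P_\beta$.

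Now let $B$ have the WEP, and fix $t$ as above. Suppose $f_{\min}(\beta)<f_{\max}(\beta)$. By Lemma \ref{semi} there are a rational number $r$ and a cylinder $[\sigma]$ such that $\beta$ is the only point of $[\sigma]$ at which $f_{\min}<r$. The pair $(r,\sigma)$ determines $\beta$. So $f_{\min}=f_{\max}$ outside a countable subset of $K$.

There are at most $\kappa$ expressions $t$ whose coefficients $b_w$ lie in the given dense subset of $B$. Let $\beta$ be outside the union of the corresponding countable sets. Then the min-norm and the max-norm agree on a subset of $P_\beta\otimes B$ that is dense for the max-norm, and hence they agree everywhere.
\end{proof}

\begin{cor}
Let $B$ be a $C^*$-algebra such that, for separable $A$, the pair $(A,B)$ is nuclear iff $A$ has the LLP. Then the density character of $B$ is at least $\cc$, which is that of $B(\ell_2)$.
\end{cor}
\begin{proof}
Taking $A=C^*(\F_\infty)$ shows that $B$ has the WEP. If its density character were less than $\cc$, then $(P_\beta,B)$ would be nuclear for some $\beta$ by Theorem \ref{test}, although $P_\beta$ fails the LLP.
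\end{proof}

\begin{rem}
Take $B=A_S$ in Theorem \ref{test}, with $S$ the set of even integers. We obtain a nuclear pair of finitely generated $C^*$-algebras in which neither algebra has the LLP and one is not even QWEP.
\end{rem}

\end{document}
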